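\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Singularities with bounded scalar curvature]{Singularities of Ricci flows with bounded scalar curvature in every dimension $n\geq 5$}
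\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Riemannian metric on a closed manifold of dimension $n\geq5$ can be changed inside an arbitrarily small ball so that its Ricci flow becomes singular in finite time while the scalar curvature stays bounded. Such flows were previously known only in an unspecified high dimension. In view of the recent extension theorem in dimension $4$, our range of dimensions is optimal.

The examples also determine how far the $4$-dimensional theorems of Bamler and Zhang can be generalized. In higher dimensions no topological condition forces the scalar curvature to blow up, the flow need not converge to an orbifold, and the $L^2$ curvature bound cannot be replaced by an $L^p$ bound for any $p>2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the question whether a Ricci flow $(M^n,(g_t)_{t\in[0,T)})$, $\partial_tg_t=-2\Ric_{g_t}$, on a closed manifold can become singular at a time $T<\infty$ if its scalar curvature $R$ is bounded. This question motivates the work of Bamler and Zhang \cite{BZ}. We answer it in all dimensions in which it was still open. In short, the following holds for each $n\geq5$.
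\begin{description}
\item[\it Singularities with bounded scalar curvature] Every closed $n$-manifold carries a Ricci flow with bounded scalar curvature and a finite-time singularity (see Theorem \ref{Thm:main}).
\item[\it Integral curvature bounds] For any given $p<\infty$, the Ricci curvature of this flow can be kept bounded in $L^p$, while the full curvature tensor is unbounded in $L^{2+1/p}$ (see Theorem \ref{Thm:main}).
\item[\it Failure of orbifold convergence] The limit at the singular time has exactly one singular point, and this is not an orbifold point (see Theorem \ref{Thm:limit}).
\end{description}

We first recall the history of the problem. At a finite singular time the Riemannian curvature is unbounded by Hamilton \cite{Ha}, and the Ricci curvature is unbounded by Sesum \cite{Se}. The same was conjectured for the scalar curvature. This is classical in dimensions $2$ and $3$, and it is known for K\"ahler flows \cite{Zh} and for Type I singularities \cite{EMT,BD}.

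Bamler and Zhang proved distance distortion, heat kernel and pseudolocality estimates under a scalar curvature bound. In dimension $4$ they deduced three results: an $L^2$ bound for the curvature tensor, blowup of the scalar curvature if $H_2(M;\mathbb F)=0$ for all fields $\mathbb F$, and convergence to an orbifold \cite[Theorem 1.8, Corollaries 1.10, 1.11]{BZ}. See also Simon \cite{Si1,Si2}. In all dimensions, Bamler \cite{Ba} obtained $L^{2-\eps}$ curvature bounds and smooth convergence away from a set of codimension $4$. Huang and Zhang \cite{HZ} recently reached the exponent $2$ for $n\leq7$.

The strongest results so far are contained in two preprints of OpenAI. The first \cite{O1} proves the conjecture in dimension $4$. The second \cite{O2} disproves it on $S^2\times S^{q+1}$ for some sufficiently large $q\geq10$, by bounding the scalar curvature of doubly warped flows constructed by Stolarski \cite{St}. That argument needs the dimension to be large, and it leaves open all dimensions between $5$ and an unspecified threshold.

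We write $\Rm$ and $\Ric$ for the Riemannian and Ricci curvature, $\Delta_L$ for the Lichnerowicz Laplacian (with leading term $\Delta=\tr\nabla^2$), and $\LL$ for the Lie derivative. Manifolds are connected. Our main result is the following.

\begin{theorem}[singularities with bounded scalar curvature]\label{Thm:main}
Let $(M^n,g^*)$ be a closed Riemannian manifold with $n\geq5$. Let $U\subset M$ be a non-empty open subset and let $1\leq p<\infty$. Then for every integer $m\geq m_0(n,p)$ there is a smooth Ricci flow $(M,(g_t)_{t\in[0,T)})$, $T<\infty$, with $g_0=g^*$ on $M\setminus U$, such that the following holds for some $C<\infty$ and all $t\in[0,T)$:
\begin{enumerate}[label=(\alph*)]
\item $|R(\cdot,t)|\leq C$ on $M$.
\item $C^{-1}(T-t)^{-m-1}\leq\max_M|{\Rm}|(\cdot,t)\leq C(T-t)^{-m-1}$.
\item $\Vert{\Ric}(\cdot,t)\Vert_{L^p(M,g_t)}\leq C$.
\item $\Vert{\Rm}(\cdot,t)\Vert_{L^{2+1/p}(M,g_t)}\to\infty$ as $t\nearrow T$.
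\end{enumerate}
\end{theorem}

The theorem applies for example to $S^5$, so \cite[Corollary 1.10]{BZ} has no analogue in higher dimensions. By (c), the Ricci bound in Sesum's theorem cannot be weakened to an $L^p$ bound for any finite $p$. By (d), the exponent $2$ in \cite{Ba,HZ} cannot be exceeded, even if the constant is allowed to depend on the flow.

Combining Theorem \ref{Thm:main} with the known results in dimensions at most $4$ gives a complete answer to the question. Only this corollary depends on \cite{O1}.

\begin{corollary}\label{Cor:dichotomy}
Let $M$ be a closed manifold of dimension $n\geq2$. The scalar curvature is unbounded at every finite-time singularity of a Ricci flow on $M$ if and only if $n\leq4$.
\end{corollary}

Next, we describe the limit of our flows at the singular time.

\begin{theorem}[failure of orbifold convergence]\label{Thm:limit}
The flows in Theorem \ref{Thm:main} can be chosen such that $(M,g_t)$ converges in the Gromov--Hausdorff sense, as $t\nearrow T$, to a compact metric space that is a smooth Riemannian manifold away from a single point. The tangent cone at this point is $\IR^{n-4}\times(\IR^4/\{\pm1\})$.
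\end{theorem}

At an isolated orbifold singularity the tangent cone is smooth away from its tip. So \cite[Corollary 1.11]{BZ} fails in every dimension $n\geq5$. We do not sharpen the distance and heat kernel estimates of \cite{BZ}, which apply to our examples. Nor do we determine the slowest blowup rate that is compatible with bounded scalar curvature.

Here is the heuristic behind the construction. The Eguchi--Hanson metrics form a family that depends on a parameter $\zeta\in\IR^3\setminus\{0\}$, and their curvature is of order $|\zeta|^{-1}$. Let $\zeta$ vary slowly with $z\in\IR^{n-4}$ and with time. To leading order, the Ricci flow of the total space is then the heat equation $\partial_t\zeta=\Delta_z\zeta$, and the scalar curvature is of order $|\partial_t\zeta|^2/|\zeta|$. If $n\geq5$, then a \emph{vector-valued} solution of this equation can reach $0$ for the first time at a single point, and it can vanish there to arbitrarily high order. The curvature then blows up, but $|\partial_t\zeta|^2/|\zeta|$ does not.

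Several ingredients come from earlier work. Brendle and Kapouleas \cite{BK} and Deruelle and Ozuch \cite{DO} glued Eguchi--Hanson metrics with a time-dependent parameter into $4$-dimensional ancient or immortal Ricci flows, using weighted norms and Liouville theorems. Finite-time Eguchi--Hanson singularities were first found by Appleton \cite{Ap}. Slowly varying families of hyperk\"ahler metrics appear in the work of Donaldson \cite{Do} and of Joyce and Karigiannis \cite{JK} on $G_2$-manifolds. High eigenmodes were used to produce fast blowup in \cite{Ve,St}. The splitting of the linear problem into an inner and an outer part follows the pattern of \cite{DPW}. Finally, we pass from a Ricci bound to a scalar curvature bound by a barrier, as is done in \cite{O2}.

Section \ref{sec:prel} contains the facts on Eguchi--Hanson spaces and on the heat equation that we need. In section \ref{sec:approx} we construct a family of approximate solutions, and in section \ref{sec:linear} we invert a damped version of the linearized flow. Section \ref{sec:flow} produces an exact solution. Theorems \ref{Thm:main} and \ref{Thm:limit} are proved in section \ref{sec:curv}.

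\section{Preliminaries}\label{sec:prel}

Set $d=n-4\geq1$ and $\alpha=\frac1{20}$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. The spaces $C^{j,\alpha}$ are parabolic H\"older spaces, and a time derivative counts twice in the order $|I|$ of a multi-index. We use the standard local $C^{1,\alpha}$ and Schauder estimates for parabolic systems with scalar principal part, in the interior and up to the initial time \cite{LSU}. Their constants stay bounded as the time-interval shrinks.

We recall DeTurck's trick \cite{DeT}. Let $g=\bar g+k$ with $|k|\leq\frac12$, and let $W^l=g^{ij}(\Gamma^l_{ij}(g)-\Gamma^l_{ij}(\bar g))$. Then
\begin{equation}\label{eq:deturck}
\begin{gathered}
-2\Ric_g+\LL_Wg=-2\Ric_{\bar g}+\Delta_Lk+\QQ(k),\\
\QQ(k)=k*\nabla^2k+\nabla k*\nabla k+\Rm*k*k .
\end{gathered}
\end{equation}
Here the operators and the curvature on the right are those of $\bar g$, and the contractions $*$ have coefficients that depend smoothly on $k$. Let $\bt$ be a vector field on space-time with $\bt(t)=1$. If $\LL_\bt g=-2\Ric_g+\LL_Wg$, then the pullback of $g$ by the flow of $\bt-W$ is a Ricci flow.

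Next, we describe the Eguchi--Hanson spaces as hyperk\"ahler quotients \cite{HKLR,Kr}. Let $J_1,J_2,J_3$ be left multiplication by the imaginary units on $\IH^2$, and let $\omega_i=\langle J_i\cdot,\cdot\rangle$. The circle $U(1)$ acts by right multiplication, with generator $K$. For $y\in\IH^2$ set
\[ s(y)=|y|,\qquad \pi_i(y)=\tfrac12\langle J_iK,y\rangle . \]
Then $\nabla\pi_i=J_iK$ and $2|\pi|\leq s^2$. We obtain a submersion
\[ \pi:\ZZ:=(\IH^2\setminus\{0\})/U(1)\longrightarrow\IR^3 . \]
Its fibers $X_\zeta=\pi^{-1}(\zeta)$ inherit hyperk\"ahler structures $(\gamma,J_i,\omega_i)$. For $\zeta\neq0$, the fiber $X_\zeta$ is an Eguchi--Hanson space. It is complete, Ricci-flat, non-flat and diffeomorphic to $T^*S^2$. The fiber $X_0$ is the flat cone $(\IR^4\setminus\{0\})/\{\pm1\}$, on which $s$ is the radius.

The vector fields $e_j=s^{-2}J_jK$ descend to $\ZZ$ and lift the coordinate fields of $\IR^3$, so they define a connection. For $v\in\IR^3$, we write $\partial_v$ for the Lie derivative along $\sum v_je_j$ of tensors on the fibers. We abbreviate it by $\partial_j$ if $v$ is the $j$-th basis vector. Since $|\partial_vs^2|\leq2|v|$, parallel transport exists along every path in $\IR^3\setminus\{0\}$.

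The unit quaternions act on $\ZZ$ from the left and rotate $\pi$. Dilations act with compact quotient, multiplying $s$ by $\lambda$ and $\pi$ by $\lambda^2$. So every smooth homogeneous tensor on $\ZZ$ is bounded by the corresponding power of $s$. A derivative along the fibers costs a factor $s^{-1}$, and $\partial_j$ costs a factor $s^{-2}$. If the tensor vanishes on $X_0$, then it equals $\sum\pi_lH_l$ for smooth homogeneous tensors $H_l$, and we gain a factor $|\zeta|s^{-2}$. For example,
\begin{equation}\label{eq:hom}
|[e_i,e_j]|\leq Cs^{-3},\qquad |{\Rm}_\gamma|\leq C|\zeta|s^{-4}.
\end{equation}
The subset $\{s\leq\lambda\}\subset X_\zeta$ has diameter at most $C\lambda$ and volume at most $C\lambda^4$. Hence
\begin{equation}\label{eq:int}
\int_{X_\zeta\cap\{s\geq\lambda\}}s^{-j}\leq C_j\max\{|\zeta|^{1/2},\lambda\}^{4-j}\qquad(j>4,\ \lambda\geq0).
\end{equation}
Define
\[ h_j=\partial_j\gamma,\qquad h(v)=\sum v_jh_j,\qquad B(v)=\partial_v\partial_v\gamma-h(v)\gamma^{-1}h(v). \]
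Part (c) of the next lemma is the reason why $\zeta$ obeys a linear heat equation. For part (a) compare \cite{GN}.

\begin{lemma}\label{Lem:EH}
The following holds on $X_\zeta$ for $\zeta\neq0$.
\begin{enumerate}[label=(\alph*)]
\item There is a closed anti-self-dual form $\eta\neq0$ with $h_j=\eta(\cdot,J_j\cdot)$. The tensors $h_j$ are trace-free and divergence-free, and $\Delta_Lh_j=0$.
\item The $h_j$ extend smoothly to $\ZZ$ and vanish on $X_0$, so $|h_j|\leq C|\zeta|s^{-4}$. Moreover, $\int\langle h_i,h_j\rangle=c_0\delta_{ij}$ for a constant $c_0>0$ that does not depend on $\zeta$.
\item $\int\langle B(v),h_j\rangle=0$ for all $v$ and $j$.
\item $|\nabla s|\leq1$ and $\Delta s^2=8$. In particular, $\Delta s\geq3s^{-1}$, and $\Delta s^{-b}\leq-b(2-b)s^{-b-2}$ for $0<b<2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Part (a).} The form $\theta=s^{-2}\langle K,\cdot\rangle$ is a connection form on each level set of $\pi$ in $\IH^2$. Let $\eta$ be the form on $X_\zeta$ that pulls back to $-d\theta$. It is not zero, because the circle bundle restricts to the Hopf bundle over the sphere $\{s^2=2|\zeta|\}$.

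The contraction of $\omega_i$ with $e_j$ is $-\theta$ if $i=j$, and it is a multiple of some $d\pi_l$ otherwise. So Cartan's formula gives $\partial_j\omega_i=\delta_{ij}\eta$ on the fibers. Applying $\partial_j$ to $\omega_i\wedge\omega_j=0$ for $i\neq j$, we get $\omega_i\wedge\eta=0$. So $\eta$ is anti-self-dual. The forms $\omega_2,\omega_3$ are constant along $e_1$, and hence so are $J_1$ and the volume form. Since $\gamma=\omega_1(\cdot,J_1\cdot)$, we obtain the formula for $h_1$, and similarly for $h_2,h_3$. The map
\begin{equation}\label{eq:iso}
(\phi_1,\phi_2,\phi_3)\longmapsto\sum\phi_j(\cdot,J_j\cdot)
\end{equation}
is a parallel isomorphism from triples of anti-self-dual forms to trace-free symmetric tensors. It takes $-(dd^*+d^*d)$ to $\Delta_L$. This gives the remaining claims.

\textit{Part (b).} The tensors $h_j=\partial_j\gamma$ and $\eta$ are defined on all of $\ZZ$. The Euler field is tangent to $\{\pi=0\}$, it preserves $\theta$, and it is annihilated by $\theta$. So it lies in the kernel of $\eta$ on $X_0$. An anti-self-dual form with a kernel vanishes. Next, viewed as an endomorphism, $\eta$ commutes with the $J_j$ and its square is a scalar. So the $h_j$ are pointwise orthogonal, $|h_j|$ is a fixed multiple of $|\eta|$, and $h_j^2$ is a scalar. Finally, $\int|\eta|^2$ is finite and invariant under rotations and dilations of $\zeta$.

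\textit{Part (c).} By symmetry, we may assume that $v$ is the first basis vector. The term $h_1^2$ is a multiple of $\gamma$, so it is orthogonal to each $h_j$. The tensor $\partial_1\partial_1\gamma$ is $J_1$-invariant, whereas $h_2,h_3$ are $J_1$-anti-invariant. Lastly, since $\tr h_1^3=0$ and the volume form is constant,
\[ 2\int\langle\partial_1\partial_1\gamma,h_1\rangle=\frac{\partial}{\partial\zeta_1}\int|h_1|^2=0 . \]

\textit{Part (d).} The first bound is clear. The form $-d(s^2)\circ J_1$ on $X_\zeta$ pulls back to $2\omega_1(y,\cdot)+4\zeta_1\theta$. So its differential is $4\omega_1-4\zeta_1\eta$. Taking the trace with respect to $\omega_1$ gives $\Delta s^2=8$.
\end{proof}

We will need the following Liouville theorem.

\begin{lemma}\label{Lem:Liouville}
Let $X=X_\zeta$ with $|\zeta|=1$. Let $k(t)$, $t\leq0$, be a continuous family of symmetric $2$-tensors on the Riemannian product $\IR^d\times X$ with $|k|\leq Cs^{-1}$. Assume that, in the sense of distributions,
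\[ \partial_tk-\Delta_Lk+h(\mu)=0,\qquad\text{where}\quad \mu_j(z,t)=c_0^{-1}\int_{\{z\}\times X}\langle k(t),h_j\rangle . \]
Then $k=0$.
\end{lemma}

\begin{proof}
Test the equation with $\varphi(z,t)\chi(s/\lambda)h_j$, where $\varphi$ has compact support. The tensor $\Delta_L(\chi(s/\lambda)h_j)$ is $O(\lambda^{-6})$ and is supported in $\{\lambda/2\leq s\leq\lambda\}$. So letting $\lambda\to\infty$ gives $(\partial_t-\Delta_z+1)\mu=0$. As $\mu$ is bounded, $\mu=0$. Thus $\partial_tk=\Delta_Lk$, so $k$ is smooth and $|\nabla k|\leq Cs^{-2}$.

By Lemma \ref{Lem:EH}(d), the function $e^{t\Delta}s^{-1}$ on $X$ decreases, as $t\to\infty$, to a harmonic function that decays at infinity. This limit is $0$. So by the maximum principle, every ancient solution of $\partial_tu=\Delta u$ on $\IR^d\times X$ with $|u|\leq Cs^{-1}$ vanishes, whether $u$ is a function or a $1$-form. This applies to the $\IR^d$-components of $k$, to its mixed components and to its trace along $X$.

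So by (\ref{eq:iso}), $k$ corresponds to three anti-self-dual forms $\phi_j$ on $X$ that depend on $(z,t)$ and solve the Hodge heat equation. The $1$-forms $d^*\phi_j$, with $d^*$ taken on $X$, solve $\partial_tu=\Delta u$, so they vanish too. Hence each $\phi=\phi_j(z,t)$ is closed and coclosed on $X$.

The refined Kato inequality $|\nabla\phi|^2\geq\frac32|\nabla|\phi||^2$ from \cite{Sea}, the Bochner formula and (\ref{eq:hom}) give $\Delta|\phi|^{1/2}\geq-Cs^{-4}$ wherever $\phi\neq0$. Comparison with $Cs^{-3/2}$ yields $|\phi|\leq Cs^{-3}$, so $\phi\in L^2$. The space of $L^2$ harmonic $2$-forms on $X$ is isomorphic to the image of $H^2_c(X)\to H^2(X)$, see \cite{HHM}. It is therefore spanned by $\eta$. Since $\mu=0$, we conclude that $k=0$.
\end{proof}

Lastly, we solve the Euclidean heat equation with a prescribed order of vanishing at the origin, by adjusting the initial data. In the next lemma, $y\in\IR^l$ and $r=(|y|^2+|t|)^{1/2}$. If $l\geq5$, then $x$ denotes the last four coordinates of $y$.

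\begin{lemma}\label{Lem:flat}
Let $\beta>4$ be a non-integer and let $\tau>0$. Consider functions $f$ on $\IR^l\times[-\tau,0]$ with $|f|\leq r^{\beta-2}$, or with $l\geq5$ and $|f|\leq r^{\beta-1}|x|^{-1}$. There is a linear solution operator $f\mapsto u$ for the equation $(\partial_t-\Delta)u=f$ with the following properties, where the constants do not depend on $\tau$:
\begin{enumerate}[label=(\alph*)]
\item $|u|\leq Cr^\beta$.
\item $u(\cdot,-\tau)\in C_c^\infty(\{|y|<\sqrt\tau\})$ and $|\nabla^ju(\cdot,-\tau)|\leq C_j\tau^{(\beta-j)/2}$.
\item If $f$ is supported in $\{|y|\leq3\sqrt\tau\}$, then $|u|\leq C\tau^{\beta/2}e^{-|y|^2/C\tau}$.
\item If $f_i\to f$ pointwise, all with the above bound, then $u_i\to u$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling we may assume that $\tau=1$. Let $H$ be the heat kernel, extended by zero to $t\leq0$, and let $u_0=H*f$. We have $|\partial^IH|\leq C_Ir^{-l-|I|}$, with Gaussian decay in $y$ for $|t|\leq1$. For the second type of bound on $f$ we also use
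\[ \int_{\{r\leq\lambda\}}|x|^{-1}\,dy\,dt\leq C\lambda^{l+1},\qquad \int H(y-y',t)|x'|^{-1}dy'\leq Ct^{-1/2}. \]
It follows that $|u_0|\leq Cr^\beta$ for $r\geq1$, and that the integrals
\[ c_I=\int\partial^IH(-\bp')f(\bp')\,d\bp',\qquad |I|<\beta, \]
converge and are uniformly bounded. The polynomial $P(\bp)=\sum c_I\bp^I/I!$ is caloric, since $H(\cdot-\bp')$ is caloric near the origin for $\bp'\neq0$.

For $r(\bp)\leq1$, split the integral that represents $u_0(\bp)-P(\bp)$ at $r(\bp')=4r(\bp)$. On the inner part we estimate each term separately, and on the outer part we use Taylor's formula. Both sums over dyadic shells are geometric, because $\beta$ is not an integer. This gives $|u_0-P|\leq Cr^\beta$.

The spatial derivatives of $H(\cdot,1)$ are linearly independent on the unit ball. So we can choose $\varphi$, linearly in $P$ and in a fixed finite-dimensional subspace of $C_c^\infty(\{|y|<1\})$, such that $e^{(t+1)\Delta}\varphi$ has the same spatial derivatives of order less than $\beta$ at the origin as $P$. Both functions are caloric, so their space-time derivatives of order less than $\beta$ agree there as well. Then $u=u_0-e^{(t+1)\Delta}\varphi$ satisfies (a) and (b). Assertion (c) follows from the decay of $H$, and (d) follows by dominated convergence.
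\end{proof}

\section{The construction of approximate solutions}\label{sec:approx}

Fix an irrational number $0<\delta<\min\{\frac1{20},\frac1p\}$ and a large integer $m$. Until the end of the paper the singular time is $t=0$.

For $(z,t)\in\IR^d\times(-\infty,0]$ set $\rho=(|z|^2+|t|)^{1/2}$. Let $P_j=e^{t\Delta}|z|^{2j}$ be the caloric polynomial with $P_j(z,0)=|z|^{2j}$. It is parabolically homogeneous of degree $2j$, and $P_j(z,-1)$ is a non-zero multiple of the Laguerre polynomial $L_j^{(d/2-1)}(|z|^2/4)$. Consecutive Laguerre polynomials have no common zero. So
\[ \zeta_0:=(P_m,P_{m+1},0) \]
solves the heat equation and vanishes only at the origin. For $\rho\leq2$ we have
\begin{equation}\label{eq:zeta0}
c\rho^{2m+2}\leq|\zeta_0|\leq C\rho^{2m},\qquad|\partial^I\zeta_0|\leq C_I\rho^{2m-|I|}.
\end{equation}

To an $\IR^3$-valued function $\zeta(z,t)$ we associate the space-time
\[ \NN_\zeta=\{(z,t,y)\;:\;y\in X_{\zeta(z,t)}\}. \]
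Let $\nu_1,\ldots,\nu_d$ and $\bt$ be the horizontal lifts of $\partial_{z_1},\ldots,\partial_{z_d}$ and $\partial_t$. On each time-slice let $\bar g$ be the metric that equals $\gamma$ on the fibers and for which the $\nu_b$ are orthonormal and normal to the fibers. On $\NN_{\zeta_0}$ we set $r=(\rho^2+s^2)^{1/2}$. Since $s^2\geq2|\zeta_0|$, we have
\begin{equation}\label{eq:slower}
s\geq cr^{m+1}\qquad\text{where }r\leq1 .
\end{equation}

We now transplant $\NN_{\zeta_0}$ into $M$. Its time-$(-1)$ slice is diffeomorphic to $\IR^d\times T^*S^2$. Since $d\geq1$ and $T^*S^2\oplus\IR$ is trivial, this is $S^2\times\IR^{n-2}$, which embeds into $\IR^n$. So we can identify this slice with an open subset $U'\subset U$.

Along a trajectory of $\bt$, the coordinate $z$ is constant and $s^2$ is Lipschitz. So each trajectory either reaches time $0$, or it has $z=0$ and $s\to0$. The second alternative occurs for a compact set $\Sigma\subset U'$ of initial points. Hence the flow of $\bt$ identifies $\NN_{\zeta_0}\cap\{t\geq-1\}$ with an open subset of
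\[ \MM:=(M\times[-1,0])\setminus(\Sigma\times\{0\}), \]
and $\{r\leq1\}$ projects into a compact subset of $U'$. Using a cutoff function, we choose a family of metrics $\bar g_0$, smooth on $\MM$, that equals the model metric near $\{r\leq1\}$ and equals $g^*$ outside $U$. Set $\bt_0=\partial_t$. Extend $r$ and $s$ from $\{r\leq1\}$ to smooth positive functions on $\MM$, with $r>1$ elsewhere. Each set $\{r\geq\lambda\}$, $\lambda>0$, is compact.

From now on we restrict to times $-\tau\leq t\leq0$. There are two small parameters, $\eps$ and $\tau\leq\frac1{100}$, which are chosen in this order after $m$. Constants $c,C$ may depend on everything fixed so far, but not on $\eps$, $\tau$ or the function $\xi$ below. We set $A=r^m$ and write
\[ f\preceq f'\qquad\text{if}\qquad f\leq Cr^{-\ell}f'\quad\text{for some $\ell$ that depends only on $n$.} \]
For functions of $(z,t)$ alone, we use $\rho$ instead of $r$ in both definitions. So (\ref{eq:slower}) says that $A\preceq s$. The symbol $\preceq$ is used finitely many times, and we take $m\geq100$ so large that $\ell\leq\frac12\delta m$ each time. Then $f\preceq f'$ implies $f\leq CA^{-\delta/2}f'$.

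Let $D_\lambda=\{|z|\leq\lambda,\ -\min\{\tau,\lambda^2\}\leq t\leq0\}$ and $D=D_1$.

\begin{definition}\label{Def:adm}
A map $\xi:D\to\IR^3$ is \emph{admissible} if
\[ \Vert\xi\Vert_{C^{3,\alpha}(D)}\leq\eps\qquad\text{and}\qquad\Vert\xi\Vert_{C^{2,\alpha}(D_\lambda)}\leq\eps\lambda^{11m/5}\quad\text{for all }0<\lambda\leq1 . \]
\end{definition}

Let $\xi$ be admissible and set $\zeta=\zeta_0+\xi$ and $a=|\zeta|^{1/2}$. For small $\eps$ we have $|\xi|\leq\frac12|\zeta_0|$ and
\begin{equation}\label{eq:slow}
A\preceq a\leq CA,\qquad|\partial^I\zeta|\leq C\rho^{-3|I|}|\zeta|\quad(|I|\leq2).
\end{equation}
Parallel transport along the segments from $\zeta_0(z,t)$ to $\zeta(z,t)$ defines a $C^{3,\alpha}$ diffeomorphism $\Theta:\NN_{\zeta_0}\to\NN_\zeta$ over $D$. It changes $s$ by a bounded factor. We pull back the metric $\bar g$ and the field $\bt$ of $\NN_\zeta$, and we define on $\MM$
\[ \bar g_\xi=\bar g_0+\chi(r)(\Theta^*\bar g-\bar g_0),\qquad\bt_\xi=\bt_0+\chi(r)(\Theta^*\bt-\bt_0). \]
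The metric $\bar g_\xi$ is locally a smooth function of $(\xi,\nabla\xi)$, so it is of class $C^{2,\alpha}$. The field $\bt_\xi$ is locally a smooth function of $(\xi,\partial_t\xi)$, so it is of class $C^{1,\alpha}$. On $\{r\leq\frac12\}$ we use $\Theta$ to compute in $\NN_\zeta$, and we often drop the index $\xi$.

Next, we introduce norms. After dilation by $s^{-1}$, every point of $\ZZ$ is the center of a chart of uniform size of the form $(x,\pi)$, $x\in\IR^4$, in which $\gamma$, $\gamma^{-1}$, $s$, $e_j$ have uniformly bounded derivatives. For $\bp\in\MM$ with $r(\bp)\leq\frac14$, we use
\[ x,\qquad (z-z(\bp))/s(\bp),\qquad (t-t(\bp))/s(\bp)^2 \]
as coordinates on a parabolic cube $Q(\bp)$ of small fixed size. For the other points we use cubes from a fixed finite atlas. All cubes are intersected with $\{-\tau\leq t\leq0\}$. The functions $r$ and $s$ vary by a bounded factor on each cube.

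In the rescaled coordinates, $\zeta_0$ and $\xi$ are replaced by $\tilde\zeta_0=s(\bp)^{-2}\zeta_0$ and $\tilde\xi=s(\bp)^{-2}\xi$. By (\ref{eq:zeta0}), (\ref{eq:slower}) and Definition \ref{Def:adm},
\[ \Vert\tilde\zeta_0-\tilde\zeta_0(\bp)\Vert_{C^j}\leq C_jr(\bp),\qquad\Vert\tilde\xi\Vert_{C^{3,\alpha}}\leq C\eps r(\bp). \]
So after rescaling, and in the norm of $C^{2,\alpha}\times C^{1,\alpha}$ on $Q(\bp)$, we have:
\begin{equation}\label{eq:close}
\begin{gathered}
(\bar g_0,\bt_0)\ \text{is $Cr$-close to the static product}\ \IR^d\times X_{\zeta_0(\bp)}\ \text{if}\ r\leq\tfrac14,\\
(\bar g_\xi,\bt_\xi)\ \text{is $C\eps r$-close to}\ (\bar g_0,\bt_0)\ \text{everywhere}.
\end{gathered}
\end{equation}
For a tensor $k$, let $|k|_{j,\alpha}(\bp)$ be its $C^{j,\alpha}$ norm on $Q(\bp)$ at scale $s(\bp)$. It is normalized so that its zeroth order term is comparable to $\sup_{Q(\bp)}|k|_{\bar g_0}$. Set
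\[ N=(3-\delta)m\notin\mathbb Z,\qquad w=r^Ns^{-1}=A^{3-\delta}s^{-1}. \]
Note that $w\leq Cr$. We define Banach spaces $\XX,\YY$ of symmetric $2$-tensors on the time-slices by
\[ \Vert k\Vert_\XX=\sup w^{-1}|k|_{2,\alpha},\qquad\Vert f\Vert_\YY=\sup s^2w^{-1}|f|_{0,\alpha}. \]

Finally, we define an approximate projection onto the tensors $h_j$. On $\NN_\zeta$ let
\[ \hat h(v)=\chi(10|z|)\,\chi(s/\rho^3)\,h(v), \]
extended by zero in the horizontal directions, and define $\hat h_j$ accordingly. These tensors are supported in $\{r\leq\frac12\}$. On their support $r\leq2\rho$ and $|\hat h_j|\leq Ca^2s^{-4}$. For $(z,t)\neq(0,0)$ set
\[ \mu_j(k)(z,t)=c_0^{-1}\int_{X_{\zeta(z,t)}}\langle k,\hat h_j\rangle,\qquad\sigma(k)=|\zeta|^{-1}\mu(k), \]
where both are understood to be zero for $|z|\geq\frac1{10}$. The error of the approximate solution, its reduced version and the damped linearization are
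\[
\begin{gathered}
E=\LL_\bt\bar g+2\Ric_{\bar g},\qquad E'=E-\hat h(\partial_t\xi-\Delta\xi),\\
\PP_\xi k=\LL_\bt k-\Delta_Lk+\hat h(\sigma(k)).
\end{gathered}
\]
By (\ref{eq:deturck}), the metric $\bar g_\xi+k$ solves the Ricci--DeTurck equation if
\begin{equation}\label{eq:system}
\PP_\xi k=-E'+\QQ(k)\qquad\text{and}\qquad\partial_t\xi-\Delta\xi=\sigma(k).
\end{equation}
The next three lemmas estimate the terms in this system, uniformly in the admissible map $\xi$.

\begin{lemma}\label{Lem:error}
We have $|E'|_{0,\alpha}+|{\Ric}_{\bar g}|\preceq A^4s^{-4}$. For $|z|\leq\frac1{20}$ we have $|\mu(E')|\preceq A^4$.
\end{lemma}

\begin{proof}
The first claim is clear for $r\geq\frac14$, so we can work in $\NN_\zeta$. Set $\gamma_b=\LL_{\nu_b}\gamma=h(\partial_b\zeta)$ and $\Omega_{bc}=[\nu_b,\nu_c]$. The map $z$ is a Riemannian submersion onto flat space with Ricci-flat fibers. The tensors $\gamma_b$ are trace-free and divergence-free on the fibers. So by O'Neill's formulas \cite[9.36]{Be}, the restriction of $\Ric_{\bar g}$ to the fibers is
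\[ -\tfrac12\sum_b\big(\LL_{\nu_b}\gamma_b-\gamma_b\gamma^{-1}\gamma_b\big)+\Omega*\Omega . \]
Its other components are sums of terms $\gamma_b*\gamma_c$, $\gamma_b*\Omega$, $\Omega*\Omega$ and $\LL_{\nu_b}\Omega$. The tensor $\LL_\bt\bar g$ restricts to $h(\partial_t\zeta)$ on the fibers, and its other components are given by the $[\bt,\nu_b]$. Since $\zeta_0$ is caloric, we get
\begin{equation}\label{eq:Evert}
E|_{\text{fiber}}=h(\partial_t\xi-\Delta\xi)-\sum_bB(\partial_b\zeta)+\Omega*\Omega .
\end{equation}
By (\ref{eq:hom}) and Lemma \ref{Lem:EH}(b), every term of $E$ and $\Ric_{\bar g}$ is a product of $j$ factors taken from $\zeta,\nabla\zeta,\nabla^2\zeta,\partial_t\zeta$, where $2\leq j\leq4$, with a smooth homogeneous coefficient of size $O(s^{-2j})$. Each factor is $\preceq A^2$ in $C^{0,\alpha}$ on the cube under consideration. As $A\preceq s$, each term is $\preceq A^4s^{-4}$. The same holds for $\hat h(\partial_t\xi-\Delta\xi)$.

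Now let $|z|\leq\frac1{20}$. In $E'$, the first term of (\ref{eq:Evert}) is multiplied by $1-\chi(s/\rho^3)$. By Lemma \ref{Lem:EH}(c), the pairing of $B$ with $\hat h_j$ equals its pairing with $\hat h_j-h_j$ over all of $X_\zeta$. So the first two terms contribute
\[ \preceq A^6\int_{\{s\geq\rho^3/2\}}s^{-8}\preceq A^6 . \]
Since $|\Omega|\preceq A^4s^{-3}$, the last term contributes $\preceq A^{10}\int s^{-10}\preceq A^4$ by (\ref{eq:int}).
\end{proof}

\begin{lemma}\label{Lem:commute}
Let $\Vert k\Vert_\XX\leq1$. Then
\begin{equation}\label{eq:crude}
|\partial^I\sigma(k)|\preceq A^{2-\delta-|I|}\qquad\text{for }|I|\leq2 .
\end{equation}
For $|z|\leq\frac1{20}$ we have moreover
\begin{equation}\label{eq:commute}
\big|(\partial_t-\Delta_z)\mu(k)-\mu(\LL_\bt k-\Delta_Lk)\big|\preceq A^{3-\delta}.
\end{equation}
\end{lemma}

\begin{proof}
The flows of $\bt$ and $\nu_b$ preserve the volume form of the fibers. So derivatives of $\mu$ are computed by taking Lie derivatives under the integral. Consider Lie derivatives along $\bt,\nu_b$ of parabolic order $1$ or $2$. By homogeneity and (\ref{eq:slow}), those of $\gamma$ are $\preceq1$ and those of $\hat h_j$ are $\preceq A^2s^{-4}$. The derivatives of $k$ of order $i\leq2$ are bounded by $CA^{3-\delta}s^{-1-i}$. Hence $|\partial^I\mu|\preceq A^{4-\delta-|I|}$ by (\ref{eq:int}), and (\ref{eq:crude}) follows from (\ref{eq:slow}).

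Let $k^v$ be the restriction of $k$ to the fibers. Consider the terms of $(\partial_t-\Delta_z)\mu$ in which at least one derivative falls on $\gamma$ or $\hat h_j$. They contain at most one spatial derivative of $k$, so they are
\begin{equation}\label{eq:rem}
\preceq\int A^{3-\delta}s^{-2}\cdot A^2s^{-4}\preceq A^{3-\delta}.
\end{equation}
The remaining term is $\mu(\LL_\bt k^v-\sum_b\LL_{\nu_b}^2k^v)$.

Next, consider the connection that is the Levi-Civita connection of $\gamma$ along the fibers, is the Lie derivative along the $\nu_b$ on vertical vectors, and makes the $\nu_b$ parallel. It differs from the Levi-Civita connection of $\bar g$ by a tensor $S$ that is linear in $\gamma_b$ and $\Omega$. We have $|S|\preceq1$, and the first derivatives of $\gamma_b$ and $\Omega$ are $\preceq s^{-1}$. Therefore
\[ \Big|(\Delta_Lk)^v-\sum_b\LL_{\nu_b}^2k^v-\Delta_L^\gamma k^v\Big|\preceq|\nabla k|+s^{-1}|k|\preceq A^{3-\delta}s^{-2}, \]
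where $\Delta_L^\gamma$ is the operator of the fiber. The contribution of this remainder is again bounded by (\ref{eq:rem}).

Finally, $\Delta_L^\gamma\hat h_j$ is supported in $\{\rho^3/2\leq s\leq\rho^3\}$ and is $\preceq A^2$. So integration by parts gives $|\mu(\Delta_L^\gamma k^v)|\preceq A^{5-\delta}$.
\end{proof}

\begin{lemma}\label{Lem:damping}
The following bounds hold.
\begin{enumerate}[label=(\alph*)]
\item $|\hat h(\sigma(k))|\leq C(a/s)s^{-2}w\,\sup(|k|/w)$, where the supremum is taken over the intersection of $\supp\hat h$ with the fiber through the given point.
\item $\Vert\hat h(\sigma(k))\Vert_\YY\leq C\sup_{\supp\hat h}w^{-1}|k|_{0,\alpha}$.
\item $|(\PP_\xi-\PP_0)k|_{0,\alpha}\leq C\eps r\,s^{-2}w\Vert k\Vert_\XX$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eq:int}) we have $|\sigma(k)|\leq C\rho^Na^{-1}\sup(|k|/w)$, which gives (a).

Parallel transport over a parabolic distance less than $ca$ in $(z,t)$ moves each point within its cube. So the same integration bounds the $C^{0,\alpha}$ norm of $\sigma(k)$ at scale $a$ by $C\rho^Na^{-1}\sup w^{-1}|k|_{0,\alpha}$. By (\ref{eq:slow}), $a$ varies by a bounded factor on the cubes that meet $\supp\hat h$. Passing from scale $a$ to scale $s$ costs a factor $(s/a)^\alpha$, which is absorbed by the factor $a/s$. This proves (b).

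For the differential part of the operator, (c) follows from (\ref{eq:close}). For the damping term, note that the $C^{2,\alpha}$ norm of $\xi$ near $(z,t)$ is at most $C\eps\rho|\zeta_0(z,t)|$. So if we replace $\zeta_0$ by $\zeta$, then $|\zeta|^{-1}$, $\gamma$ and $\hat h_j$ change by at most $C\eps\rho$ times the bounds used in the proof of (b).
\end{proof}

\section{Estimates for the linearized equation}\label{sec:linear}

In this section we take $\xi=0$. We construct a right inverse of $\PP_0$. Tensors in $\XX$ vanish to high order as $r\to0$, so we cannot prescribe their initial data. We can, however, keep the initial data small and localized.

\begin{proposition}\label{Prop:linear}
For sufficiently small $\tau$ there is a linear map $\GG:\YY\to\XX$ with $\PP_0\GG=\operatorname{id}$ and $\Vert\GG\Vert\leq C$. At time $-\tau$, the tensor $\GG f$ is smooth, it is supported in $\{r\leq2\sqrt\tau\}$, and $|\GG f|\leq C\Vert f\Vert_\YY\, r^{N-1}$.
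\end{proposition}

\begin{proof}
\textit{Step 1.} We first add a potential that turns the weight into a supersolution. We have $|\nabla r|+|(\partial_t-\Delta)r^2|\leq C$. By Lemma \ref{Lem:EH}(d) and (\ref{eq:close}), $(\partial_t-\Delta)s^{-1}\geq(1-Cr)s^{-3}$. Therefore
\[ (\partial_t-\Delta)w\geq\big((1-Cr)s^{-2}-Cr^{-1}s^{-1}-Cr^{-2}\big)w\geq\big(\tfrac12s^{-2}-C_1r^{-2}\big)w . \]
Set
\[ \Lambda=C_1+1,\qquad V=\Lambda r^{-2}\chi\big(r/(2\sqrt\tau)\big),\qquad\tilde w=e^{\Lambda t/\tau}w . \]
Then $\tilde w$ is comparable to $w$, and
\begin{equation}\label{eq:super}
(\partial_t-\Delta+V)\tilde w\geq(\tfrac12s^{-2}+\tau^{-1})\tilde w .
\end{equation}

Given $f\in\YY$, let $k_1$ be the solution of
\[ (\PP_0+V)k_1=f,\qquad k_1(\cdot,-\tau)=0 . \]
It exists for all $t<0$. Indeed, on compact subintervals of $[-\tau,0)$ this is a linear parabolic system on a closed manifold, perturbed by a bounded operator of order zero that is local in time. We claim that for small $\tau$
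\begin{equation}\label{eq:sup}
|k_1|\leq C\Vert f\Vert_\YY\,w .
\end{equation}

Suppose not. Then we find $\tau_i\to0$, solutions $k^i$ with right-hand sides $\Vert f^i\Vert_\YY\to0$, and points $\bp_i$ with $-\tau_i<t(\bp_i)<0$, such that $|k^i|\leq\tilde w$ up to time $t(\bp_i)$, with equality at $\bp_i$. By (\ref{eq:hom}) and (\ref{eq:close}), we have
\[ |{\Rm}|+|\partial_t\bar g_0|\leq C(a/s+r)s^{-2}. \]
Here and below we read $a/s$ as $1$ where $r>\frac14$. Kato's inequality, Lemma \ref{Lem:damping}(a) and (\ref{eq:super}) give at $\bp_i$
\[ \tfrac12+s^2\tau_i^{-1}\leq C\big(\Vert f^i\Vert_\YY+a/s+r\big). \]
The right-hand side is bounded. So $s(\bp_i)\to0$, and then $r(\bp_i)\to0$ by (\ref{eq:slower}). Using the inequality once more, we get $s(\bp_i)\leq Ca(\bp_i)$.

Rescale parabolically by $a(\bp_i)^{-1}$ around $\bp_i$, and divide $k^i$ by $w(\bp_i)$. After passing to a subsequence, the backgrounds converge to a static product $\IR^d\times X_\zeta$ with $|\zeta|=1$. Since $a/\rho^3\to0$, the potential and the right-hand side tend to zero, and the cutoff functions in $\hat h$ tend to $1$. The rescaled tensors are bounded by $Cs^{-1}$ on compact sets, and also on the part of $\supp\hat h$ that lies over a bounded set of $(z,t)$.

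By the $C^{1,\alpha}$ estimates, which hold up to the initial time, a subsequence converges locally uniformly to a non-zero limit $k$ with $|k|\leq Cs^{-1}$. The integrals $\mu_j$ converge by dominated convergence. The limit is either ancient, or it has zero initial data and we extend it by zero to earlier times. In both cases it contradicts Lemma \ref{Lem:Liouville}. This proves (\ref{eq:sup}).

Now (\ref{eq:sup}), Lemma \ref{Lem:damping}(a) and the $C^{1,\alpha}$ estimates give $|k_1|_{1,\alpha}\leq C\Vert f\Vert_\YY w$. Then Lemma \ref{Lem:damping}(b) and the Schauder estimates give $\Vert k_1\Vert_\XX\leq C\Vert f\Vert_\YY$.

\textit{Step 2.} We remove the potential by solving a Euclidean heat equation. Assume that $\Vert f\Vert_\YY=1$, and let $\psi=\chi(4|\zeta_0|/s^2)$. Parallel transport along the segments from $\zeta_0(z,t)$ to $0$ gives coordinates $(z,x,t)$, $x\in X_0$, on $\supp\psi$, in which $\frac12s^2\leq|x|^2\leq\frac32s^2$. In these coordinates, the rescaled coefficients of $\partial_t-\Delta_L$ differ from those of the Euclidean heat operator by $O(a^2s^{-2}+r)$ in $C^{0,\alpha}$. This follows from (\ref{eq:close}) and the smoothness of $\gamma$ near $X_0$.

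We view $\psi Vk_1$ as a tensor on $\IR^n\times[-\tau,0]$ that is invariant under $x\mapsto-x$. It is bounded by $Cr^{N-2}|x|^{-1}$ and supported in $\{|(z,x)|\leq3\sqrt\tau\}$. Apply Lemma \ref{Lem:flat} with $\beta=N-1$ to each component, and symmetrize. We obtain an invariant tensor $u$ with $(\partial_t-\Delta)u=\psi Vk_1$. By the Schauder estimates at scale $|x|$, we have on $\supp\psi\cap\{r\leq\frac14\}$
\begin{equation}\label{eq:u}
|u|_{2,\alpha}\leq Cr^{N-1}=C(s/r)w .
\end{equation}
Set $k_2=\psi\,\chi(r\tau^{-1/4})\,u$. Then $\Vert k_2\Vert_\XX\leq C$. The tensor
\[ \PP_0(k_1+k_2)-f=\PP_0k_2-Vk_1 \]
is supported in $\{r\leq2\tau^{1/4}\}$. It is a sum of four kinds of terms, which we measure against the weight $s^{-2}w$.
\begin{enumerate}[label=(\roman*)]
\item The difference between the coefficients contributes $C(a^2s^{-2}+r)(s/r)\leq Cr$, by (\ref{eq:u}).
\item The derivatives of $\psi$ and the term $(1-\psi^2)Vk_1$ are supported where $s\leq Ca$. They contribute $Ca/r\leq Cr$.
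\item The derivatives of $\chi(r\tau^{-1/4})$ contribute less than any power of $\tau$, by Lemma \ref{Lem:flat}(c).
\item On $\supp\hat h$ we have $s/r\leq Cr^2$. So the damping term contributes $C\tau^{1/2}$, by (\ref{eq:u}) and Lemma \ref{Lem:damping}(b).
\end{enumerate}
Thus the linear map $\GG_0f=k_1+k_2$ satisfies $\Vert\PP_0\GG_0-\operatorname{id}\Vert\leq C\tau^{1/4}$. For small $\tau$ we can set $\GG=\GG_0(\PP_0\GG_0)^{-1}$. The claims on the initial data follow from Lemma \ref{Lem:flat}(b) and (\ref{eq:u}), since $k_1(\cdot,-\tau)=0$.
\end{proof}

\section{The construction of the Ricci flow}\label{sec:flow}

We solve the first equation in (\ref{eq:system}) for each admissible $\xi$. Then we use a fixed point argument to solve the second.

\begin{lemma}\label{Lem:k}
If $\eps$ and $\tau$ are sufficiently small, then for each admissible $\xi$ there is a tensor $k_\xi$ with
\[ \Vert k_\xi\Vert_\XX\leq C\qquad\text{and}\qquad\PP_\xi k_\xi=-E'+\QQ(k_\xi). \]
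At time $-\tau$ it is smooth, supported in $\{r\leq2\sqrt\tau\}$ and bounded by $Cr^{N-1}$. The map $\xi\mapsto k_\xi\in\XX$ is continuous with respect to the $C^{3,\alpha}(D)$ norm.
\end{lemma}

\begin{proof}
Let $\XX_0\subset\XX$ be the closed subspace of tensors whose initial data are supported in $\{r\leq2\sqrt\tau\}$. On $\XX_0$ we consider
\[ F_\xi(k)=\GG\big({-E'}+\QQ(k)-(\PP_\xi-\PP_0)k\big). \]
Lemma \ref{Lem:error} gives $|E'|_{0,\alpha}\preceq A^3s^{-3}=A^\delta s^{-2}w$. Hence
\begin{equation}\label{eq:Esmall}
|E'|_{0,\alpha}\leq CA^{\delta/2}s^{-2}w ,
\end{equation}
and $\Vert\GG E'\Vert_\XX\leq C_2$ for some constant $C_2$. By Lemma \ref{Lem:damping}(c), we can fix $\eps$ such that $\Vert\GG(\PP_\xi-\PP_0)\Vert\leq\frac14$.

Let $k\in\XX_0$ and $\lambda>0$. On $\{r\leq\lambda\}$ we have $|k|_{1,\alpha}\leq C\lambda\Vert k\Vert_\XX$, because $w\leq Cr$. On $\{r\geq\lambda\}$ the initial data vanish once $\tau\ll\lambda^2$, so there $|k|_{1,\alpha}\leq C(\lambda)\tau^{1/2}\Vert k\Vert_\XX$. Thus
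\[ \sup|k|_{1,\alpha}\leq o(1)\Vert k\Vert_\XX\qquad\text{as }\tau\to0 . \]
Each term of $\QQ$ is at least quadratic and has at most one factor $\nabla^2k$. So on the ball of radius $2C_2$ in $\XX_0$, the Lipschitz constant of $\QQ:\XX_0\to\YY$ tends to zero with $\tau$, uniformly in $\xi$. For small $\tau$, the map $F_\xi$ is therefore a $\frac12$-contraction of this ball. Let $k_\xi$ be its fixed point. It solves the equation because $\PP_0\GG=\operatorname{id}$, and its initial data are described by Proposition \ref{Prop:linear}.

Now let $\xi_i\to\xi$ in $C^{3,\alpha}(D)$, with all maps admissible. On each compact set $\{r\geq\lambda\}$, the tensors $E'$ and the coefficients of $\PP$ and $\QQ$ converge in $C^{0,\alpha}$. The set $\{r\leq\lambda\}$ contributes at most $C\lambda^{\delta m/2}+C\lambda$ to the $\YY$-norms of $E'$, $\QQ(k)$ and $(\PP_{\xi_i}-\PP_0)k$. This follows from (\ref{eq:Esmall}), from $w\leq Cr$ and from Lemma \ref{Lem:damping}(c). So $F_{\xi_i}\to F_\xi$ uniformly on the ball, and the fixed points converge.
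\end{proof}

The bound $|\sigma(k_\xi)|\preceq A^{2-\delta}$ from (\ref{eq:crude}) is too weak for the second equation, since $|\zeta_0|\leq CA^2$. The damping term allows us to gain almost a full power of $A$.

\begin{lemma}\label{Lem:sigma}
The function $\sigma=\sigma(k_\xi)$, extended by zero to the origin, satisfies
\[ \Vert\sigma\Vert_{C^{0,2\alpha}(D_\lambda)}\leq C\tau^{1/25}\lambda^{12m/5}\quad(0<\lambda\leq2),\qquad\Vert\sigma\Vert_{C^{1,2\alpha}(D_2)}\leq C\tau^{1/25}. \]
\end{lemma}

\begin{proof}
Write $k=k_\xi$ and $\mu=\mu(k)$. We apply the projection $\mu(\cdot)$ to the equation for $k$ in the region $|z|\leq\frac1{20}$. By Lemma \ref{Lem:EH}(b), (\ref{eq:int}) and (\ref{eq:crude}),
\[ |\mu(\hat h(\sigma))-\sigma|\leq Ca^4\rho^{-12}|\sigma|\preceq A^{6-\delta}. \]
Since $|\QQ(k)|\leq Cs^{-2}w^2$, we have
\[ |\mu(\QQ(k))|\preceq A^{8-2\delta}\int s^{-8}\preceq A^{4-2\delta}. \]
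Together with Lemma \ref{Lem:error} and (\ref{eq:commute}), this gives
\begin{equation}\label{eq:mueq}
\big|(\partial_t-\Delta_z+|\zeta|^{-1})\mu\big|\preceq A^{3-\delta}.
\end{equation}
In particular, the left-hand side is at most $CA^{29/10}$.

Consider the barrier $\Psi=|\zeta_0|A^{29/10}$. By (\ref{eq:slow}) we have $|(\partial_t-\Delta_z)\Psi|\leq C\rho^{-6}\Psi$, while $|\zeta|^{-1}\geq c\rho^{-2m}$. So there is a constant $0<\rho_1<\frac1{20}$ such that
\[ (\partial_t-\Delta_z+|\zeta|^{-1})\Psi\geq\tfrac14A^{29/10}\qquad\text{for }\rho\leq\rho_1 . \]
For $\rho\geq\rho_1$ we have $|\mu|\leq C\Psi$ by (\ref{eq:crude}). At time $-\tau$, the bound $|k|\leq Cr^{N-1}$ gives
\[ |\mu|\leq C\rho^{N-1}a^2(1+|\log a|)\preceq|\zeta_0|A^{3-\delta}, \]
so $|\mu|\leq C\Psi$ there as well. Apply the maximum principle to each component of $\mu$ on compact subintervals of $[-\tau,0)$. We obtain $|\mu|\leq C\Psi$ everywhere. Combining this with (\ref{eq:crude}), we get
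\begin{equation}\label{eq:two}
|\sigma|\leq CA^{29/10},\qquad|\nabla^2\sigma|+|\partial_t\sigma|\leq CA^{-1/10}.
\end{equation}

We also have $|\sigma|\leq C\tau A^{-1/10}$. For $\rho\leq3\sqrt\tau$ this follows from the first bound in (\ref{eq:two}). For $\rho\geq3\sqrt\tau$ it follows from the second, since $\sigma(z,-\tau)=0$. Taking a weighted geometric mean with the first bound gives
\[ |\sigma|\leq C\tau^{1/10}A^{13/5}. \]
We interpolate between this bound and the second bound in (\ref{eq:two}), on parabolic cubes of size $\rho/10$. For $0<\vartheta<2$, the H\"older seminorm of order $\vartheta$ on such a cube is at most
\[ C\big(\tau^{1/10}A^{13/5}\big)^{1-\vartheta/2}A^{-\vartheta/20}+C\rho^{-\vartheta}\tau^{1/10}A^{13/5}. \]
This is at most $C\tau^{1/25}A^{12/5}$ for $\vartheta=\frac1{10}$, and at most $C\tau^{1/25}A$ for $\vartheta=1$ and $\vartheta=\frac{11}{10}$. For pairs of points that do not lie in a common cube, we use the pointwise bounds on $\sigma$ and $\nabla\sigma$. The lemma follows.
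\end{proof}

\begin{proposition}\label{Prop:exist}
For sufficiently small $\tau$ there is an admissible $\xi$ such that $g=\bar g_\xi+k_\xi$ is smooth on $M\times[-\tau,0)$ and satisfies
\[ \LL_{\bt_\xi}g=-2\Ric_g+\LL_Wg . \]
Moreover, $g(-\tau)=g^*$ on $M\setminus U$.
\end{proposition}

\begin{proof}
The admissible maps form a closed convex subset $\mathcal A\subset C^{3,\alpha}(D)$. Fix a non-integer $\beta\in(\frac{12}5m,\frac{12}5m+1)$. For $\xi\in\mathcal A$, let $\Phi(\xi)$ be the restriction to $D$ of the solution of
\[ (\partial_t-\Delta)u=\sigma(k_\xi) \]
given by Lemma \ref{Lem:flat}, applied componentwise on $\IR^d$. By Lemma \ref{Lem:sigma}, $|u|\leq C\tau^{1/25}\rho^\beta$, and the bounds on the initial data carry the same factor $\tau^{1/25}$. The Schauder estimates on $D_\lambda\subset D_{2\lambda}$ give
\[ \Vert u\Vert_{C^{2,\alpha}(D_\lambda)}\leq C\tau^{1/25}\lambda^{12m/5-3},\qquad\Vert u\Vert_{C^{3,2\alpha}(D)}\leq C\tau^{1/25}. \]
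So for small $\tau$, the set $\Phi(\mathcal A)$ is a relatively compact subset of $\mathcal A$.

If $\xi_i\to\xi$ in $\mathcal A$, then $\sigma(k_{\xi_i})\to\sigma(k_\xi)$ pointwise by Lemma \ref{Lem:k}. Hence $\Phi(\xi_i)\to\Phi(\xi)$ pointwise by Lemma \ref{Lem:flat}(d), and thus in $C^{3,\alpha}(D)$ by compactness. By Schauder's fixed point theorem, $\Phi$ has a fixed point $\xi$. The pair $(\xi,k_\xi)$ solves (\ref{eq:system}), so $g$ solves the stated equation.

The initial data of $\xi$ and $k_\xi$ are smooth. Suppose that $\xi\in C^{j+1,\alpha}$ and $k_\xi\in C^{j,\alpha}$ on compact subintervals of $[-\tau,0)$, for some $j\geq2$. Then $\sigma(k_\xi)\in C^{j,\alpha}$, so $\xi\in C^{j+2,\alpha}$. Hence $\bar g_\xi\in C^{j+1,\alpha}$ and $\bt_\xi\in C^{j,\alpha}$. The Schauder estimates for the equation of $k_\xi$ then give $k_\xi\in C^{j+1,\alpha}$. So $g$ is smooth by induction.

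Finally, $g(-\tau)$ differs from $\bar g_0(-\tau)$ only in $\{r\leq1\}$, which lies over $U$.
\end{proof}

\section{Curvature bounds and the limit at the singular time}\label{sec:curv}

Let $g=\bar g+k$ be the solution from Proposition \ref{Prop:exist}. Pull it back by the flow of $\bt-W$, starting from the identity at time $-\tau$, and shift time by $T:=\tau$. This gives a smooth Ricci flow on $M\times[0,T)$ whose initial metric equals $g^*$ outside $U$. All remaining assertions are invariant under diffeomorphisms, so we continue to work with $g$ on $\MM$.

We have $|k|_{2,\alpha}\leq Cw\leq Cr$ and $|W|\leq Cr/s$. So by (\ref{eq:close}), on each rescaled cube with $r\leq\frac14$,
\begin{equation}\label{eq:gclose}
\begin{gathered}
g\ \text{is $Cr$-close in $C^2$ to the product}\ \IR^d\times X_{\zeta_0(\bp)},\\
\bt-W\ \text{is $Cr$-close in $C^0$ to its static time vector field}.
\end{gathered}
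\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
\textit{Step 1.} We bound the Ricci curvature. By Lemma \ref{Lem:error} and $A\preceq s$,
\[ |{\Ric}_g|\leq C|{\Ric}_{\bar g}|+Cs^{-2}w\preceq A^{3-\delta}s^{-3}\preceq A^\delta s^{-2\delta}. \]
Therefore
\begin{equation}\label{eq:Ric}
|{\Ric}_g|\leq Cs^{-2\delta}.
\end{equation}
In each time-slice the set $\{s\leq\lambda\}$ has volume at most $C\lambda^4$. As $2\delta p<4$, assertion (c) follows.

\textit{Step 2.} We bound the scalar curvature. Let $\Box=\bt-W-\Delta_g$, which corresponds to the heat operator of the Ricci flow. By Lemma \ref{Lem:EH}(d) and (\ref{eq:gclose}), we have $\Box s\leq-(3-Cr)s^{-1}$ for $r\leq\frac14$. By compactness of the sets $\{r\geq\lambda\}$, it follows that $\Box s\leq-s^{-1}+C$ everywhere. On the other hand, (\ref{eq:Ric}) and $4\delta<1$ give
\[ 0\leq\Box R=2|{\Ric}_g|^2\leq C_3s^{-1}. \]
So $\Box(R+C_3s)\leq C$. Since $s>0$ and the initial metric is smooth, the maximum principle bounds $R$ from above. It also bounds $R$ from below by its initial minimum. This proves (a).

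\textit{Step 3.} We determine the size of the full curvature tensor. By (\ref{eq:slower}) and $r\geq|t|^{1/2}$,
\[ |{\Rm}_g|\leq Cs^{-2}\leq C|t|^{-m-1}. \]
The Eguchi--Hanson spaces are non-flat and mutually homothetic. So by (\ref{eq:gclose}), if $\rho(z,t)$ is small, then $|{\Rm}_g|\geq c|\zeta_0|^{-1}$ on a subset of the fiber over $(z,t)$ of volume at least $c|\zeta_0|^2$.

Let $z_*$ be a zero of $P_m(\cdot,-1)$. Then $|\zeta_0(|t|^{1/2}z_*,t)|\leq C|t|^{m+1}$, which gives the lower bound in (b) for $t$ close to $0$. For the remaining times it holds by continuity, as no time-slice is flat. Lastly, by (\ref{eq:zeta0}) we have for $t$ close to $0$
\[ \int_M|{\Rm}_g|^{2+1/p}\,dg\geq c\int_{\{|z|^2\leq|t|\}}|\zeta_0|^{-1/p}\,dz\geq c|t|^{d/2-m/p}. \]
This tends to infinity if $m>dp/2$, which proves (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:limit}]
Let $M^{\mathrm{reg}}\subset M$ be the open set of points whose trajectory under $\bt-W$ reaches the time-$0$ slice of $\MM$. Every point of that slice is reached, and along all other trajectories $r\to0$. On $M^{\mathrm{reg}}$ the Ricci flow has locally bounded curvature. So by Shi's estimates \cite{Sh} it converges smoothly to a metric $g_T$, which is isometric to $g(0)$.

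For small $\lambda$, the part of any time-slice on which $r\leq\lambda$ has diameter at most $C\lambda$. Indeed, each of its points can be joined within its fiber to $\{s=\lambda\}$ by a path of length at most $C\lambda$. Moreover, the set $\{|z|\leq\lambda,\ s=\lambda\}$ is uniformly bilipschitz to the corresponding subset of $\IR^d\times X_0$. On the complement of $\{r\leq\lambda\}$, the metrics $g(t)$ converge uniformly. Since $r$ is Lipschitz, the completion of $(M^{\mathrm{reg}},g_T)$ is obtained by adding one point, and this completion is the Gromov--Hausdorff limit of the flow.

Now rescale $g(0)$ by $\lambda^{-2}$ and let $\lambda\to0$. Fix $\vartheta>0$. We have $|\zeta_0|\leq Cr^{2m}$. So by (\ref{eq:gclose}), the rescaled metrics converge locally uniformly to the flat metric of $\IR^d\times X_0$ outside the tube $\{s<\vartheta\lambda\}$.

It remains to check that the tube changes rescaled distances by at most $C\vartheta+o(1)$ on bounded sets. Each point of the tube is within distance $C\vartheta$ of its boundary, and a flat geodesic can be pushed out of the tube at the cost $C\vartheta$. Conversely, suppose that a path first enters the tube over $z$ and last leaves it over $z'$, in rescaled coordinates. Its length between these two points is at least $(1-o(1))|z-z'|$, while their flat distance is at most $|z-z'|+C\vartheta$. Letting $\vartheta\to0$ shows that the tangent cone is $\IR^d\times(\IR^4/\{\pm1\})$.
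\end{proof}

\end{document}
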